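# Dynamic Minimum Spanning Forest from Random Cycle Certificates: Las Vegas, Non-Amortized, and $\log^{3+o(1)} n$ Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a Las Vegas algorithm that maintains the exact minimum spanning forest of a graph under edge insertions and deletions. Every single update takes $\log^{3+o(1)} n$ expected time, also against an adaptive adversary who sees the forest. The best published bound, even with amortization, is $O(\log^4 n/\log\log n)$ [Holm, Rotenberg and Wulff-Nilsen ESA'15]. Without amortization, a polylogarithmic bound with an unspecified exponent was obtained only recently, using expander decomposition and pruning [Meierhans, Probst Gutenberg and Yeh FOCS'26].

Our algorithm uses neither expanders nor sketches. It certifies that an edge is outside the forest by storing a closed walk on which that edge is the heaviest. The main tool samples such walks for almost all non-forest edges, in $\log^{o(1)} n$ time per edge, so that each edge of the graph lies on only $\log^{1+o(1)} n$ of them in expectation. This load is optimal up to the $o(1)$ term.

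## 1 Introduction

The *dynamic minimum spanning forest* (MSF) problem asks for a data structure with the following operations on a weighted undirected graph $G$ with $n$ nodes.

- **Preprocess**$(G)$: read the initial graph and output its minimum spanning forest $F$.
- **Insert**$(e)$: add the weighted edge $e$ to $G$ and output the changes to $F$.
- **Delete**$(e)$: remove $e$ from $G$ and output the changes to $F$.

Dynamic spanning forest and dynamic connectivity are special cases. An *amortized* bound on the update time controls only the average over a sequence of updates. A *worst-case* bound applies to each update separately. For a randomized algorithm it may hold in expectation or with high probability.

For amortized time, Holm, de Lichtenberg and Thorup [HLT01] achieved $O(\log^4 n)$ in 1998. Holm, Rotenberg and Wulff-Nilsen [HRW15] saved a factor of $\log\log n$. The best known lower bound is $\Omega(\log n)$ [PD06].

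For worst-case time, the $O(\sqrt n)$ bound of [Fre85, EGIN97] stood for about two decades. Kapron, King and Mountjoy [KKM13] reached polylogarithmic time for spanning forest, later improved to $O(\log^4 n)$ [GKKT15]. These algorithms are Monte Carlo, must hide their forest from the adversary, and do not give the exact MSF. Nanongkai and Saranurak [NS17] and Wulff-Nilsen [Wul17] beat $\sqrt n$ polynomially with Las Vegas algorithms against adaptive adversaries, for spanning forest and MSF respectively. Their use of expander decompositions led to $n^{o(1)}$ time [NSW17], also deterministically [CGL+20]. It then led to polylogarithmic time, first in expectation for spanning forest [MP26] and then with high probability for MSF [MPY26]. The last two bounds are stated without an exponent, and they inherit the logarithmic factors of expander decomposition and of worst-case expander pruning.

Nanongkai and Saranurak asked for algorithms that are about as fast as that of [KKM13], but never err, tolerate adaptive adversaries, and solve harder problems such as MSF.

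**Our Contributions.** We obtain these three properties with an expected time bound that is below all the bounds above, including the amortized ones.

**Theorem 1.1.** *There is a randomized dynamic MSF algorithm that is always correct and, against any adaptive adversary, spends expected time*
$$\log^3 n\cdot 2^{O(\sqrt{\log\log n})}=\log^{3+o(1)}n$$
*on each update. It answers connectivity queries in $O(\log n)$ time. If the graph never has more than $m$ edges, the preprocessing time is $O((n+m)\log^2 n)$ and the space is $(n+m)\log^{1+o(1)}n$.*

A reduction of Bernstein, Forster and Henzinger [BFH19] turns this into a high-probability bound.

**Corollary 1.2.** *There is a randomized dynamic MSF algorithm that is always correct and, against any adaptive adversary, spends $\log^{5+o(1)}n$ time on each update with high probability.*

We do not obtain a deterministic algorithm with polylogarithmic worst-case time. That was the final goal named in [NS17], and it remains open. Also, our adversary sees all outputs but not the internal state, whereas [NS17, MP26] can reveal their past random bits.

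**Related techniques.** Meierhans and Probst Gutenberg [MP26] observed that an edge can be ignored while a stored path between its endpoints survives, and proposed low-congestion embeddings as a route to dynamic connectivity. We follow this route. They noted that no near-linear-time construction with polylogarithmic congestion is known, even with randomization. The same holds for the closely related short cycle decompositions and low-congestion cycle covers [CGP+18, PY19]. We ask only for small *expected* congestion, as in Räcke's tree distributions [Räc08], but our cycles must respect the weights and be sampled in almost constant time per edge.

Our sampler modifies the clustering of Baswana and Sen [BS07]. Random choices of the attaching edge in that clustering were used for dynamic spanners in [BKS12, BFH19]. Levels of doubling size, each with a compressed copy of the forest, go back to [HK01, HLT01].

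## 2 Overview

Call a closed walk a *certificate* for an edge $f$ if it traverses $f$ once and otherwise only lighter edges. While all edges of the walk exist, $f$ is not in the MSF. We keep certificates for most non-forest edges and put the others in a small *pool*. When an edge is deleted, all edges whose certificates pass through it move to the pool. A replacement edge, if there is one, is then found by scanning the pool.

This is efficient only if few certificates pass through any one edge. Fundamental cycles of $F$ do not qualify, since one tree edge can lie on all of them.

**Sampling certificates (Section 5).** Suppose that degrees are large. Each edge grows a walk of lighter edges from each of its endpoints. After $j$ steps, all these walks end in a random set $R_j$ of nodes, and $R_j$ shrinks geometrically. If two edges at a node lead to the same node of $R_j$, the heavier one obtains a certificate.

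The remaining edges at the node lead to *distinct* members of $R_j$. We sort them by weight and cut them into blocks of equal size $b$. All edges of a block continue through one random edge of the preceding block, chosen among those that lead to $R_{j+1}$. By distinctness, an edge is chosen with probability at most $1/b$. If it is chosen, it takes over the walks of at most $b$ edges. These factors cancel exactly, so the expected load grows additively with the number of steps.

We cannot afford to scan the graph in each of nearly $\log n$ steps. We therefore stop after $\log^{o(1)}n$ steps, regard the walks as the edges of a much denser graph, and start again with a faster sampling rate. Only $O(\sqrt{\log\log n})$ such stages are needed.

**The dynamic algorithm (Section 6).** There are $O(\log n)$ levels of certificates. Level $j$ is rebuilt every $2^j$ updates, on a randomly shifted schedule. A deletion breaks $\log^{1+o(1)}n$ certificates per level in expectation, so $\log^{2+o(1)}n$ edges enter the pool. Each is then processed by $O(\log n)$ rebuilds.

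To obtain Theorem 1.1, a rebuild may spend only $\log^{o(1)}n$ time per edge. In particular, it cannot make even one dynamic-tree operation per edge to extract the relevant part of $F$. We avoid this by recording the position of an edge in a top tree when it enters the pool, and reusing the record after the tree has changed.

**Organization.** Section 3 fixes the model and lists the known results we use. Section 4 shows how to extract compressed copies of $F$. Section 5 constructs the certificates. Section 6 proves Theorem 1.1 and Corollary 1.2.

## 3 Preliminaries

We work on a word RAM with words of $\Omega(\log n)$ bits. The graph $G$ is simple and its weights are integers that fit in a word. Ties are broken by the names of the endpoints, so weights are distinct and the MSF is unique. A reinserted edge counts as a new edge. We are given a bound $m\le n^2$ on the number of edges; its value affects only space and preprocessing time.

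Logarithms are binary, and
$$\gamma=2^{c\sqrt{\log\log n}}$$
for a sufficiently large constant $c$. The *cycle rank* of a multigraph is the number of edges outside a spanning forest.

**Definition 3.1.** An *adaptive adversary* chooses each update as a function of the earlier outputs. An algorithm has *expected worst-case update time* $T$ if, for every such adversary and every $t$, the expected time spent on update $t$ is at most $T$.

Our algorithm always outputs the unique MSF. So once the adversary's own coins are fixed, the update sequence does not depend on ours. We may therefore analyze a fixed update sequence.

We use three known results.

**Fact 3.2 (Sorting [Han04]).** *$N$ keys of $O(1)$ words each can be sorted deterministically in $O(N\log\log N)$ time.*

A *cluster* of a tree is a connected set $C$ of edges with at most two *boundary* nodes. These are the nodes of $C$ that are incident to edges outside $C$, and we write $\partial C$ for them. A *top tree* is a binary tree of clusters. Its leaves are the edges, its root is the whole tree, and each internal cluster is the edge-disjoint union of its two children.

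**Fact 3.3 (Top trees [AHLT05, Section 2]).** *Top trees of height $O(\log n)$ can be maintained for a forest in $O(\log n)$ worst-case time per link or cut. Each operation destroys and creates $O(\log n)$ clusters. A cluster is created after its children and destroyed before them. Its edge set and boundary do not change during its life. Top trees also support connectivity queries and heaviest-edge-on-a-path queries in $O(\log n)$ time.*

**Fact 3.4 ([BFH19, Theorem 1.1]).** *Suppose a data structure stores $\mathrm{poly}(n)$ items, can be built in polynomial time, and has expected worst-case update time $T$ on every fixed update sequence. Then one can maintain $O(\log n)$ copies of it, with a pointer to a copy that is up to date, so that each update takes $O(T\log^2 n)$ time with high probability.*

## 4 Basic Tool: Skeletons of a Dynamic Forest

**Definition 4.1 (Skeleton).** Let $F$ be a weighted forest with some nodes designated as *terminals*. A *skeleton* is a graph $S$ on a subset of the nodes, including the terminals, such that:

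- each edge $xy$ of $S$ stands for the $x$–$y$ path of $F$ and has the weight of the heaviest edge on that path;
- these paths are edge-disjoint;
- terminals that are connected in $F$ are connected in $S$.

Every path or cycle of $S$ expands to a trail of $F$. Hence $S$ is a forest, and its path between two terminals expands to their path in $F$.

**Theorem 4.2.** *Let $F$ be a weighted forest on $n$ nodes that undergoes $O(1)$ links and cuts per step. There is a deterministic data structure with preprocessing time $O(n\log^2n)$ and time $O(\log^2 n)$ per step that supports the following operations after step $t$.*

- *$\mathsf{finger}(v)$: return a record of size $O(\log n)$, called a finger of $v$, in $O(\log n)$ time.*
- *$\mathsf{skeleton}(Z,d)$: given a list $Z$ of fingers, each taken after one of the steps $t-d,\dots,t$, return a skeleton of the current forest with their nodes as terminals. It has size $O(|Z|+d\log n)$ and is found in $O((|Z|+d\log n)\log\log n)$ time.*
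- *$\mathsf{locate}(S,e)$: given a skeleton $S$ returned earlier, find the edge of $S$ whose path contained $e$ at that time, if there is one, in $O(\log^2 n)$ time.*
- *$\mathsf{reset}()$: invalidate all fingers and skeletons.*

*We assume that $|Z|$ and the number $T$ of steps between resets are polynomial in $n$. The time for a reset, and the space apart from fingers and skeletons, are $O((n+T)\log n)$.*

*Proof.* Attach a permanent pendant edge to every node and maintain top trees by Fact 3.3. Each cluster stores an identifier, its creation time, and whether it is alive. Destroyed clusters are kept until the next reset. Each cluster keeps the history of its parents in a search tree ordered by time, and each edge does the same for its leaf clusters. Thus the chain of clusters above any edge or cluster, at any time since the last reset, can be recovered in $O(\log^2 n)$ time.

**Summaries.** If $C$ is a descendant of $D$, call the edge set $D\setminus C$ a *ring*. Its *ports* are its nodes in $\partial C\cup\partial D$. The ports of a cluster are its boundary nodes. In both cases only ports are incident to outside edges.

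The *summary* of a ring or cluster keeps the edges on paths between its ports and then suppresses the non-port nodes of degree two. Each resulting edge is labeled with the maximum weight on its path. There are at most four ports, so a summary has constant size.

The summary of a cluster is computed in constant time from those of its children, and we store it. For $C\subset D\subset E$, the summary of $E\setminus C$ is computed in constant time from those of $E\setminus D$ and $D\setminus C$. In both cases this works because every shared node, and every port of the union, is a port of each part that contains it. Finally, if $C$ is a child of $D$, then $D\setminus C$ is its sibling and has the same ports.

**Fingers.** A finger of $v$ consists of:

- the array $C_0\subset C_1\subset\dots\subset C_\ell$ of clusters that contain the pendant edge of $v$;
- the bit string of left and right turns along this path;
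- a balanced binary tree over the array, which stores the summary of the ring spanned by each of its nodes.

It is built in $O(\log n)$ time and yields the summary of any ring $C_b\setminus C_a$ in $O(\log\log n)$ time.

**Skeletons.** Let $\Gamma$ be the set of live clusters that contain the pendant edge of a terminal. Call a cluster *young* if it was created in a step later than $t-d$, and *old* otherwise. There are $O(d\log n)$ young clusters. Descendants of a live old cluster are live and old.

The live old clusters that contain the pendant edge of a terminal already existed when its finger was taken. They therefore form exactly the longest prefix of the finger whose entries are live and old. Binary search finds the last entry of this prefix, which we call an *anchor*. From each anchor, or from the current leaf if the prefix is empty, climb and mark parents until reaching a root or a marked cluster. This finds all young clusters of $\Gamma$ in $O(|Z|+d\log n)$ time.

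Next, sort the terminals below each anchor by their bit strings from that anchor, using Fact 3.2, and remove duplicates. Find the lowest common ancestor of each consecutive pair by binary search. These are exactly the clusters at or below the anchor that have two children in $\Gamma$. A scan with a stack gives their ancestor relations.

Call a cluster of $\Gamma$ a *joint* if it is young, an anchor, a leaf, a cluster with two children in $\Gamma$, or one of those two children. There are $O(|Z|+d\log n)$ joints, and they include the roots of $\Gamma$.

Suppose a joint $D$ has exactly one child in $\Gamma$. Let $C$ be the highest joint below $D$, and call $D\setminus C$ the *piece* of $D$. If $D$ is young, then $C$ is its child and the summary of the piece is stored. If $D$ is old, a finger provides the summary.

We return the union $S$ of these summaries, together with the terminals. The pieces and the terminals' pendant edges partition the trees that contain terminals. Pieces meet only at ports, and a terminal is a port of every piece containing it. So a path between terminals splits into port-to-port paths within pieces, and $S$ is a skeleton. With $S$ we store its creation time and its joints, sorted by identifier.

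**Locating an edge.** Recover the chain of clusters above $e$ at the time $S$ was built, and find the lowest joint $D$ on it. If there is no such chain or joint, then $e$ lies on no path of $S$. Otherwise $e$ belongs to the piece $D\setminus C$.

Recompute the summary of this piece with the weight of $e$ set to $+\infty$. This needs $O(\log n)$ compositions, first along the chain above $e$ and then along the chain from $C$ to $D$. The answer is the summary edge of infinite weight, if there is one. ∎

## 5 Random Cycle Certificates

Let $K$ be a multigraph with distinct edge weights. Our walks are too long to write out, so we store them with sharing.

**Definition 5.1.** A *walk system* on $K$ is a sequence of walks. It begins with the single edges of $K$. Each later walk is stored as a concatenation of pointers to earlier walks, each taken forwards or backwards. For a family $\mathcal W$ of walks, $\lambda_e(\mathcal W)$ is the total number of times they traverse $e$. The *load* $\lambda_e$ is this number for the whole system.

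With reverse pointers, all walks through $e$ can be listed in $O(\lambda_e)$ time. Indeed, each pointer followed into a walk accounts for a different traversal of $e$ by that walk.

**Definition 5.2.** A *thread* is a walk that traverses its heaviest edge exactly once. This edge is its *core*, and the weight of the thread is the weight of its core. A closed thread is a *certificate* for its core.

The endpoints of an edge with a certificate are joined by a walk of lighter edges. Such an edge is therefore not in the MSF.

**Theorem 5.3 (Certificate sampling).** *Let $K$ have $N\le\mathrm{poly}(n)$ edges and cycle rank $r$. In $O(N\gamma)$ time one can sample a walk system on $K$ and a set $X$ of edges, each with a designated certificate in the system, such that*

1. *$\mathbb E[r-|X|]\le r/(4\log n)$, and*
2. *$\mathbb E[\lambda_e]\le\gamma\log n$ for every edge $e$ of $K$.*

The factor $\log n$ in the load is necessary. In a cubic graph of girth $\Omega(\log n)$, a constant fraction of the edges must receive certificates, and each certificate has length $\Omega(\log n)$.

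The construction works with *thread graphs*. These are multigraphs whose edges are threads with distinct cores. We use two observations throughout.

- **(A)** A concatenation of edges of a thread graph, in which the heaviest one occurs once, is a thread with the same core as that edge. This holds because lighter threads contain only edges lighter than that core.
- **(B)** Suppose the walks of $\mathcal W$ are concatenations of edges of a thread graph $J$. Suppose also that, conditioned on $J$, each edge of $J$ is used at most $a$ times in expectation. Then $\mathbb E[\lambda_e(\mathcal W)]\le a\,\mathbb E[\lambda_e(J)]$.

To *certify* a thread means to produce a certificate for its core. We sort the edges of $K$ once by Fact 3.2. After that, every thread graph can be kept in order of weight.

### 5.1 One Clustering Stage

**Lemma 5.4.** *Let $J$ be a thread graph with $\nu$ nodes and at most $M$ edges. Let $k\ge2$ be a power of two and let $h\ge1$. In $O(h(M+\nu))$ time one can classify each edge of $J$ as certified, abandoned or surviving, and replace the survivors by threads with the same cores. These threads form a thread graph $J'$, and:*

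1. *the expected number of nodes of $J'$ is $\nu/k^h$;*
2. *the expected number of abandoned edges is at most $h(k^2\nu+2Me^{-k})$;*
3. *in expectation, each edge of $J$ is used at most $2h+1$ times by the edges of $J'$, and $O(h^2)$ times by all new walks together.*

**The algorithm.** A loop of $J$ is its own certificate, so we certify and remove all loops. The other edges become *active*. Let $R_0$ be the node set of $J$.

After step $j$, every active edge $f$ has a *tail* $\tau_j(f,v)$ at each endpoint $v$. This is a walk from $v$ to a node of $R_j$ that uses only edges of $J$ lighter than $f$. The tail $\tau_0(f,v)$ is the empty walk at $v$.

For $j=1,\dots,h$, step $j$ does the following. In items 1–4, "active" refers to the beginning of the step.

1. For each active edge $f$ and each endpoint $v$, let $u$ be the other endpoint. The *extension* $\pi_j(f,v)$ traverses $f$ from $v$ to $u$ and then follows $\tau_{j-1}(f,u)$. Its last node is the *target* of $f$ at $v$.
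2. At each node $v$, scan the incident active edges by increasing weight.
   - Call $f$ *repeated* at $v$ if an earlier edge in the scan has the same target. Let $g$ be the last such edge. Then $\pi_j(f,v)$ followed by the reverse of $\pi_j(g,v)$ certifies $f$.
   - Cut the sorted list of the other edges at $v$ into consecutive *blocks* of size $k^2$. The last block may be shorter.
3. Form $R_j$ by keeping each node of $R_{j-1}$ independently with probability $1/k$.
4. At each node $v$, consider each block other than the last. Choose a *pivot* $p$ uniformly among its edges whose target is in $R_j$, if there are any. For every edge $f$ of the next block, set $\tau_j(f,v)=\pi_j(p,v)$.
5. An edge that is repeated at some endpoint is certified and becomes inactive. Any other edge stays active if it received a tail at both endpoints, and is abandoned otherwise.

The survivors are the edges that are active after step $h$. A survivor $f=uv$ is replaced by the reverse of $\tau_h(f,u)$, then $f$, then $\tau_h(f,v)$. The node set of $J'$ is $R_h$.

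A pivot may itself become inactive in the same step. This does no harm, since it remains a walk in $K$.

*Proof of Lemma 5.4.* A pivot is lighter than every edge of the next block, so tails have the stated property by induction. By (A), the closed walks in item 2 are certificates, and the edges of $J'$ are threads with the right cores.

Each new walk consists of $O(1)$ pointers, and a nonempty tail is just a pointer to an extension. Repeated targets are detected with a time-stamped array. So a step takes $O(M+\nu)$ time. Property 1 is immediate.

Let $\mathcal F_j$ denote all random choices up to and including step $j$. The blocks of step $j$ are determined by $\mathcal F_{j-1}$. The targets within one block are distinct nodes of $R_{j-1}$, so they are sampled independently. Hence a full block has no pivot with probability $(1-1/k)^{k^2}\le e^{-k}$. By symmetry, each edge $g$ of a full block at $v$ also satisfies
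$$\Pr[g\text{ is a pivot at }v\text{ in step }j\mid\mathcal F_{j-1}]\le 1/k^2. \tag{1}$$

An edge is abandoned only if, at one of its endpoints, it is in the first block or follows a block without a pivot. In one step, at most $k^2\nu$ edges are of the first kind. In expectation at most $2Me^{-k}$ are of the second kind. This proves Property 2.

For Property 3, call a pair $(f,v)$ a *$j$-end* if $f$ is active after step $j$ and $v$ is an endpoint of $f$.

**Claim 5.5.** *In expectation, each edge of $J$ occurs at most $2j$ times in total in the tails $\tau_j(f,v)$ of all $j$-ends.*

*Proof.* Unrolling the definition of such a tail visits one $i$-end for each $i=j,j-1,\dots,0$. Let $c_i(x)$ be the number of these tails that visit the $i$-end $x$, and put $c_i(x)=0$ if $x$ is not an $i$-end. We show by downward induction on $i$ that
$$\mathbb E[c_i(x)\mid\mathcal F_i]\le1 .$$
This holds for $i=j$.

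Let $g=uv$. If $g$ is not a pivot at $v$ in step $i$, then $c_{i-1}(g,u)=0$. If it is, then $c_{i-1}(g,u)$ is the sum of $c_i(f,v)$ over the at most $k^2$ edges $f$ of the next block. The induction hypothesis gives
$$\mathbb E[c_{i-1}(g,u)\mid\mathcal F_i]\le k^2\cdot\mathbf 1[g\text{ is a pivot at }v\text{ in step }i].$$
By (1), the expectation of the right side given $\mathcal F_{i-1}$ is at most one. This completes the induction.

The number of occurrences of $g$ is $\sum_{i=0}^{j-1}\big(c_i(g,u)+c_i(g,v)\big)$, and the claim follows. ∎

The edges of $J'$ use each survivor once and each final tail once. So they use an edge of $J$ at most $2h+1$ times in expectation. Similarly, the extensions of step $j$ use it at most $2+2(j-1)=2j$ times in expectation. Each extension is part of at most two certificates, once in the role of $f$ and once in the role of $g$. Summing over the steps gives $O(h^2)$. ∎

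### 5.2 Reaching a Large Constant Degree

Lemma 5.4 is useful only when $\nu$ is much smaller than $M$. We reach this situation with a constant number of Borůvka steps, using random mating.

**Lemma 5.6.** *Fix a constant $\Delta\ge1$. Given a thread graph with $M$ edges, one can in $O(M)$ time classify each edge as certified, contracted or surviving, and replace the survivors by threads with the same cores, so that:*

1. *the new thread graph has at most $M/\Delta$ nodes in expectation;*
2. *the contracted edges form a forest in the input graph;*
3. *each input edge is used $O(1)$ times by all new walks together.*

*Proof.* Repeat the following $\lceil\log_{4/3}(4\Delta)\rceil$ times.

Certify and remove all loops, and discard isolated nodes. Color each node red or blue, independently and uniformly. Consider each red node $v$ of degree at most $4\Delta$ whose lightest edge $g$ leads to a blue node $u$. Declare $g$ contracted and remove $v$, prolonging every other edge at $v$ through $g$ to $u$. By (A), the prolonged edges are threads with unchanged cores.

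One repetition uses each edge at most $4\Delta$ times, which gives Property 3.

If we identify threads by their cores, the current graph is obtained from the input by contractions and by removing loops and isolated nodes. The edges contracted in one repetition form node-disjoint stars. This gives Property 2.

At most $M/(2\Delta)$ nodes have degree above $4\Delta$. Every other node that is not discarded is removed with probability $1/4$. So the node counts $\nu$ and $\nu'$ before and after a repetition satisfy $\mathbb E[\nu'\mid\nu]\le\frac34\nu+\frac{M}{8\Delta}$. Initially there are at most $2M$ non-isolated nodes. The final expected count is therefore at most $\frac{2M}{4\Delta}+\frac{M}{2\Delta}=M/\Delta$. ∎

### 5.3 Combining the Stages

**Lemma 5.7.** *Let $K$ have $N\le\mathrm{poly}(n)$ edges, sorted by weight, and cycle rank $r$. In $N\cdot2^{O(\sqrt{\log\log n})}$ time one can certify a set of edges whose removal leaves expected cycle rank at most $r/2$. Each edge receives expected load at most $2^{O(\sqrt{\log\log n})}\log n$.*

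*Proof.* Assume $r\ge1$. Repeatedly delete nodes of degree at most one. Then replace each maximal path with interior nodes of degree two by a single thread, and replace each component that is a cycle by a loop. Call the result $J_0$.

The threads of $J_0$ are edge-disjoint, so $\lambda_e(J_0)\le1$. Its cycle rank is $r$. Each component is a single loop or has minimum degree three, so $J_0$ has $M\le3r$ edges. Deleting edges from $J_0$ changes the cycle rank exactly as deleting their cores from $K$ does.

Set
$$H=2^{\lceil\sqrt{\log\log n}\rceil+2},\qquad k_1=64,\qquad h_s=\min\{k_s,H\},\qquad k_{s+1}=k_s^{\,1+h_s/4}.$$
Apply Lemma 5.6 with $\Delta=k_1^4$ to obtain $J_1$. Then, for $s=1,2,\dots$ and as long as $k_s^4<16M$, apply Lemma 5.4 to $J_s$ with parameters $k_s,h_s$ to obtain $J_{s+1}$. Let $q$ be the number of these stages, and let $\nu_s\le 2M$ be the number of nodes of $J_s$.

**Remaining cycle rank.** Since $k_{s+1}^4=k_s^4\cdot k_s^{h_s}$, induction gives $\mathbb E[\nu_s]\le M/k_s^4$. Since $h_s\le k_s$, the expected number of edges abandoned in stage $s$ is at most
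$$k_s\left(\frac{M}{k_s^2}+2Me^{-k_s}\right)\le\frac{2M}{k_s}.$$
The sum over all stages is at most $4M/k_1=M/16$.

After the last stage, $\Pr[\nu_{q+1}\ge1]\le M/k_{q+1}^4\le1/16$. So in expectation at most $M/16$ edges survive.

Every uncertified edge of $J_0$ was contracted, was abandoned, or survived. The contracted ones form a forest. The expected remaining cycle rank is therefore at most $M/8\le r/2$.

**Running time.** While $k_s<H$ we have $k_{s+1}\ge2^{k_s}$, so there are $O(\log^*n)$ such stages. Every later stage multiplies $\log k_s$ by at least $2^{\sqrt{\log\log n}}$. A stage is run only if $\log k_s=O(\log n)$. Hence $q=O(\sqrt{\log\log n})$, and the time is $O(N+qHM)$.

**Load.** By Lemma 5.6, the walks created before the first stage traverse $e$ only $O(1)$ times. If $q\ge1$, then by (B) and Lemma 5.4 the expected load from the stages is at most $O(qH^2)\prod_{s\le q}(2h_s+1)$. The product telescopes:
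$$\prod_{s\le q}(2h_s+1)\le8^q\prod_{s\le q}\Big(1+\frac{h_s}{4}\Big)=8^q\,\frac{\log k_{q+1}}{\log k_1}\le 8^qH\log k_q .$$
Since $\log k_q=O(\log n)$, the expected load is at most $2^{O(\sqrt{\log\log n})}\log n$. ∎

*Proof of Theorem 5.3.* Apply Lemma 5.7 a total of $\lceil\log(4\log n)\rceil$ times, each time to $K$ without the edges certified so far. Let $X$ be the set of all certified edges. No edge of $X$ is in the MSF of $K$, so $K-X$ has cycle rank $r-|X|$. This gives Property 1. The times and expected loads of the $O(\log\log n)$ applications add up, which gives the time bound and Property 2. ∎

## 6 Las Vegas Dynamic MSF with $\log^{3+o(1)}n$ Update Time

Let $L=\lceil\log(n+m)\rceil$. We store $F=\mathrm{MSF}(G)$ in the structure of Theorem 4.2. We also store it in separate top trees for connectivity and path queries. Edge records are found through a balanced search tree.

The non-forest edges are partitioned into a *pool* $P$ and sets $X_0,\dots,X_L$. Each of them knows its set and holds a finger of each endpoint. *Level $j$* stores, from its last rebuild, a set $U_j\supseteq X_j$ of edges, a skeleton $S_j$, and a walk system on $K_j=S_j\cup U_j$.

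### 6.1 Preprocessing and Rebuilding

The procedure $\mathsf{rebuild}(i)$ rebuilds levels $i,i-1,\dots,0$.

> **Algorithm 6.1: $\mathsf{rebuild}(i)$ at time $t$.**
>
> 1. Let $U=P\cup X_0\cup\dots\cup X_i$. If $i=L$, call $\mathsf{reset}()$ and take new fingers for all edges of $U$.
> 2. For $j=i,i-1,\dots,0$:
>    - (a) Set $U_j=U$ and $S_j=\mathsf{skeleton}(Z,\min\{2^j,t\})$, where $Z$ lists the fingers held by $U_j$.
>    - (b) Apply Theorem 5.3 to $K_j=S_j\cup U_j$ with fresh random bits. Let $X_j$ be the certified set.
>    - (c) Set $U=U_j\setminus X_j$. We say that level $j$ *passes down* these edges. Take new fingers for them.
> 3. Set $P=U$.

Each edge of $U_j$ is heavier than all edges on the path of $F$ between its endpoints. Hence $S_j$ is the MSF of $K_j$, and so $X_j\subseteq U_j$. Lemma 6.3 below shows that the fingers in step 2(a) are recent enough.

To preprocess, compute $F$, put all other edges in $P$, and call $\mathsf{rebuild}(L)$ at time $0$. Also draw an offset $\sigma$ uniformly from $\{0,\dots,2^L-1\}$.

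### 6.2 Handling Updates

> **Algorithm 6.2: update number $t$.**
>
> 1. To insert $e$:
>    - If $e$ joins two trees of $F$, add it to $F$.
>    - Otherwise find the heaviest edge of the cycle in $F+e$. Put that edge in $P$, and let $F$ be the rest of $F+e$.
> 2. To delete $e$:
>    - (a) For each level $j$, find the edge of $K_j$ that is $e$ or stands for a path through $e$, if there is one. Use binary search in $U_j$ and $\mathsf{locate}(S_j,e)$. List the designated certificates through this edge, and move those of their cores that are still in $X_j$ to $P$.
>    - (b) If $e\notin F$, remove it from $P$. If $e\in F$, cut it and scan $P$. Move the lightest edge that reconnects the two trees, if there is one, from $P$ to $F$.
> 3. Take fingers for the edges that entered $P$ in this update and are still there.
> 4. Call $\mathsf{rebuild}(i)$ for the largest $i\le L$ such that $2^i$ divides $t+\sigma$.

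If the deleted edge is in some $X_j$, its own certificate passes through it. So step 2(a) moves it to $P$ before step 2(b) removes it.

We call an edge that enters $P$ in step 1 or 2(a) an *arrival*.

### 6.3 Correctness

**Lemma 6.3.** *Suppose level $j<L$ is rebuilt at time $t$, and let $t'\le t$ be the time of the latest rebuild of level $j+1$. Then $t-t'\le\min\{2^j,t\}$. Every edge of $U_j$ was passed down by level $j+1$ at time $t'$ or arrived during $(t',t]$. In particular, its fingers were taken at time $t'$ or later.*

*Proof.* If $t'=t$, then $U_j$ is exactly the set just passed down.

Otherwise $t+\sigma$ is an odd multiple of $2^j$. So $t'=\max\{0,t-2^j\}$, and $U_j=P\cup X_0\cup\dots\cup X_j$. Right after time $t'$, this union was the set passed down by level $j+1$. Since then it has gained edges only through arrivals. ∎

**Lemma 6.4.** *For every outcome of the random choices, $F=\mathrm{MSF}(G)$ after every update.*

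*Proof.* Take the certificate of an edge $f\in X_j$ and expand its skeleton edges to their paths. The result is a certificate for $f$ in the graph at the time level $j$ was built. When any edge of this walk is deleted, step 2(a) removes $f$ from $X_j$. So, after that step, every edge of every $X_j$ has a certificate in the updated graph and is not in its MSF.

Step 1 is the standard rule for an insertion. When a forest edge is deleted, the MSF gains the lightest edge across the resulting cut, if there is one. By the previous paragraph this edge is in no $X_j$. It is therefore in $P$, and step 2(b) finds it. ∎

### 6.4 Running Time

Fix the update sequence, as justified in Section 3. Put
$$A=(L+1)\,\gamma\log n=O(\gamma\log^2n).$$
In the next two lemmas we also fix $\sigma$, which fixes the times of all rebuilds.

**Lemma 6.5.** *In each update, the expected number of arrivals is at most $A$. The expected time spent listing certificates is $O(A)$.*

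*Proof.* An insertion causes at most one arrival.

Consider the deletion of $e$, and a level $j$. Condition on all random choices made before the latest application of Theorem 5.3 at that level. This determines $K_j$. Since $e$ is fixed, it also determines the edge $\hat e$ of $K_j$ found in step 2(a). There is at most one such edge, because the skeleton paths are edge-disjoint and contain no edge of $U_j$.

The number of arrivals from level $j$ is at most $\lambda_{\hat e}$, and the listing time is $O(\lambda_{\hat e})$. By Theorem 5.3, $\mathbb E[\lambda_{\hat e}]\le\gamma\log n$. Now sum over the $L+1$ levels. ∎

**Lemma 6.6.** *At each rebuild of level $j$, we have $\mathbb E|U_j|\le2^{j+1}A$. The expected number of edges passed down is at most $2^{j-1}A/\log n$.*

*Proof.* The cycle rank of $K_j$ is $|U_j|$. So the second bound follows from the first by Theorem 5.3.

We prove the first by downward induction on $j$. For $j=L$ we have $|U_L|\le m\le2^L$. For $j<L$, Lemmas 6.3 and 6.5 give
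$$\mathbb E|U_j|\le\frac{2^{j}A}{\log n}+2^jA\le2^{j+1}A. \qquad∎$$

*Proof of Theorem 1.1.* Correctness is Lemma 6.4. Connectivity queries are answered by the top trees.

**Steps 1–3.** Level $0$ is rebuilt after every update. So before an update, the pool is the set last passed down by level $0$. By Lemmas 6.5 and 6.6, its expected size during the update is at most $2A$.

Locating the deleted edge in all levels takes $O(L\log^2n)$ time, and listing certificates takes expected time $O(A)$. Scanning the pool and taking fingers cost $O(\log n)$ per edge. The expected total is $O(L\log^2n+A\log n)=O(\gamma\log^3n)$.

**Step 4.** By Theorems 4.2 and 5.3, rebuilding level $j$ takes time
$$O\big((|U_j|+2^j\log n)\,\gamma+|U_j\setminus X_j|\log n\big).$$
For $j=L$, the reset and the new fingers add $O(2^L\log n)$. By Lemma 6.6, the expected time is $O(2^jA\gamma)$, conditioned on any value of $\sigma$ for which the rebuild takes place. Discarding the previous contents of the level obeys the same bound.

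For a fixed $t\ge1$, level $j$ is rebuilt at time $t$ with probability exactly $2^{-j}$ over $\sigma$. The expected rebuilding time in update $t$ is therefore
$$\sum_{j=0}^{L}2^{-j}\cdot O(2^jA\gamma)=O(\gamma^2\log^3n)=\log^3n\cdot2^{O(\sqrt{\log\log n})}.$$

**Preprocessing and space.** At time $0$, the forest structures take $O((n+m)\log^2 n)$ time to build, and each level takes $O(m\gamma+m\log n)$ time. The total is $O((n+m)\log^2n)$.

A skeleton never has more than $O(n)$ edges or joints, so each level occupies $O((n+m)\gamma)$ space. A reset occurs every $2^L=O(n+m)$ updates, so the fingers and the top tree history occupy $O((n+m)\log n)$ space. The total is $(n+m)\log^{1+o(1)}n$. ∎

*Proof of Corollary 1.2.* Apply Fact 3.4 to Theorem 1.1. All copies maintain the same forest, so we can report the changes recorded for the latest update by any copy that is up to date. The outputs are again determined by the updates alone, so the bound holds against adaptive adversaries. ∎

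## References

[AHLT05] S. Alstrup, J. Holm, K. de Lichtenberg, M. Thorup. Maintaining information in fully dynamic trees with top trees. *ACM Trans. Algorithms*, 2005.

[BFH19] A. Bernstein, S. Forster, M. Henzinger. A deamortization approach for dynamic spanner and dynamic maximal matching. SODA 2019. arXiv:1810.10932.

[BKS12] S. Baswana, S. Khurana, S. Sarkar. Fully dynamic randomized algorithms for graph spanners. *ACM Trans. Algorithms*, 2012.

[BS07] S. Baswana, S. Sen. A simple and linear time randomized algorithm for computing sparse spanners in weighted graphs. *Random Structures & Algorithms*, 2007.

[CGL+20] J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. FOCS 2020.

[CGP+18] T. Chu, Y. Gao, R. Peng, S. Sachdeva, S. Sawlani, J. Wang. Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions. FOCS 2018.

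[EGIN97] D. Eppstein, Z. Galil, G. F. Italiano, A. Nissenzweig. Sparsification: a technique for speeding up dynamic graph algorithms. *J. ACM*, 1997.

[Fre85] G. N. Frederickson. Data structures for on-line updating of minimum spanning trees, with applications. *SIAM J. Comput.*, 1985.

[GKKT15] D. Gibb, B. Kapron, V. King, N. Thorn. Dynamic graph connectivity with improved worst case update time and sublinear space. arXiv:1509.06464.

[Han04] Y. Han. Deterministic sorting in $O(n\log\log n)$ time and linear space. *J. Algorithms*, 2004.

[HK01] M. Henzinger, V. King. Maintaining minimum spanning forests in dynamic graphs. *SIAM J. Comput.*, 2001.

[HLT01] J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. *J. ACM*, 2001.

[HRW15] J. Holm, E. Rotenberg, C. Wulff-Nilsen. Faster fully-dynamic minimum spanning forest. ESA 2015.

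[KKM13] B. Kapron, V. King, B. Mountjoy. Dynamic graph connectivity in polylogarithmic worst case time. SODA 2013.

[MP26] S. Meierhans, M. Probst Gutenberg. Dynamic connectivity with expected polylogarithmic worst-case update time. SODA 2026. arXiv:2510.08297.

[MPY26] S. Meierhans, M. Probst Gutenberg, Y.-C. Yeh. Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time. FOCS 2026. arXiv:2610.00491.

[NS17] D. Nanongkai, T. Saranurak. Dynamic spanning forest with worst-case update time: adaptive, Las Vegas, and $O(n^{1/2-\epsilon})$-time. STOC 2017.

[NSW17] D. Nanongkai, T. Saranurak, C. Wulff-Nilsen. Dynamic minimum spanning forest with subpolynomial worst-case update time. FOCS 2017.

[PD06] M. Pătraşcu, E. D. Demaine. Logarithmic lower bounds in the cell-probe model. *SIAM J. Comput.*, 2006.

[PY19] M. Parter, E. Yogev. Low congestion cycle covers and their applications. SODA 2019.

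[Räc08] H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.

[Wul17] C. Wulff-Nilsen. Fully-dynamic minimum spanning forest with improved worst-case update time. STOC 2017.
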